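\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remarks}[section]

\renewcommand{\P}{\mathbf{P}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dep}{depth}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The surface term in the mean length of\\ random Euclidean minimal matchings}
\author{Claude}
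\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The shortest matching of $n$ independent uniform points in a convex body $K\subset\R^d$ of unit volume, $d\ge2$, has mean length asymptotic to $\beta n^{1-1/d}$. We prove that there is a second term, equal to $\gamma|\partial K|n^{1-2/d}$, where $|\partial K|$ is the surface area and $\gamma>0$ depends only on the dimension. On the flat torus this term vanishes. In the plane, the mean length minus $\beta\sqrt n$ therefore converges to a universal multiple of the perimeter. Subadditivity only bounds the order of such a correction, and no radius of stabilisation is known for the problem. The proof shows instead that most of the alternating paths created by a boundary are short. It rests on linear programming duality, a small-ball estimate, and a bound on the cost of changing the parity of a Poisson sample at distant places.
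\end{abstract}

\section{Introduction}

Let $d\ge2$, and let $K\subset\R^d$ be a convex body, that is, a compact convex set with non-empty interior. Write $\vol(K)$ for its volume and $|\partial K|$ for its surface area. We consider the shortest way of pairing up random points of $K$. We show that its mean length is the sum of a volume term and a surface term, up to an error of smaller order, and that the surface term disappears under periodic boundary conditions.

\medskip
{\bf Matchings} Throughout, $\Omega$ is either a dilate $tK$, $t\ge1$, or a flat torus $\T_R=\R^d/R\Z^d$, $R\ge1$, and $|x-y|$ is the distance in $\Omega$. A finite set $X\subset\Omega$ is called even or odd according to its cardinality $\#X$. A \emph{matching} of $X$ is a family $M$ of $\lfloor\#X/2\rfloor$ disjoint pairs of points of $X$, drawn as shortest segments and called edges. One point is thus left unmatched when $X$ is odd. Let $|M|$ be the total length of the edges, and let
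\[
L(X)=\min\{|M|:\ M\text{ is a matching of }X\}.
\]
We write $X+U$ for the symmetric difference of two sets, and $X+x$ for $X+\{x\}$. Three elementary facts are used repeatedly.
\begin{itemize}
\item[(F1)] A finite graph drawn in $\Omega$, whose set of odd-degree vertices is $X$, has length at least $L(X)$.
\item[(F2)] If $X$ is odd, then $L(X)=\min_{z\in\Omega}L(X+z)$.
\item[(F3)] If $U$ is even, then $|L(X+U)-L(X)|\le L(U)$, and $L(U)$ is at most the length of any tree whose vertex set contains $U$.
\end{itemize}
The graph in (F1) contains edge-disjoint paths that pair up $X$, so (F1) is the triangle inequality. (F2) follows from the definition, and (F3) from the first two facts.

\medskip
{\bf Random input} Let $\eta_\Omega$ be a Poisson process of unit intensity on $\Omega$. We use the multivariate Mecke formula \cite{LP} freely. Since $d\ge2$, the level sets of $x\mapsto|x-y|$ and of $x\mapsto|x-y|-|x-y'|$, $y\ne y'$, are negligible. Hence, almost surely, every subset of $\eta_\Omega$ has a unique optimal matching; see also \cite{HJW}. The letters $C,c$ stand for positive constants that depend only on $d$ and $K$ and need not be the same at each occurrence.

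\medskip
{\bf Background} Beardwood, Halton and Hammersley \cite{BHH} found the first order asymptotics of the travelling salesman tour. Their theorem was extended to matchings and other subadditive functionals by Papadimitriou \cite{Pap}, Steele \cite{Ste} and Rhee \cite{Rhee93}: there is $\beta=\beta(d)>0$ such that $\E L(\eta_{[0,t]^d})\sim\beta t^d$. The speed of convergence was studied by Jaillet \cite{Jai}, by Alexander \cite{Ale}, who proved a conjecture of \cite{BHH} on this point, and by Redmond and Yukich \cite{RY}. The outcome, see \cite[Chapter 5]{Yuk}, is
\begin{equation}\label{eq:classical}
\E L(\eta_{[0,t]^d})=\beta t^d+O(t^{d-1}).
\end{equation}
For the planar travelling salesman tour, Rhee \cite{Rhee94} showed that the error term has exactly this order.

These estimates come from cutting the cube into smaller cubes. A cut costs an undetermined multiple of its area, so the method cannot identify a term of order $t^{d-1}$. To our knowledge \eqref{eq:classical} has not been improved, and it was not known in any dimension $d\ge2$ whether its error term, divided by $t^{d-1}$, converges. On the torus, subadditivity gives the same bound and no better. The numerical determinations of $\beta$ in \cite{BM,HBM} are carried out on the torus on the premise, supported by the simulations, that there is no surface term there.

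When the local contributions to a functional stabilise quickly, in the sense of \cite{PY}, a surface term can be computed from a half-space. No such property is known for $L$: moving one point may rearrange the pairs along an arbitrarily long path. Even the variance bound $O(n^{1-2/d})$ for $n$ uniform points in the cube was obtained only recently, by Feng \cite{Feng}.

\medskip
{\bf Main result} Put $\alpha=1/(60d+110)$. The following theorem is proved in Section \ref{sec:proof-main}.

\begin{theorem}\label{thm:poisson}
There is a constant $\gamma=\gamma(d)>0$ such that, for every convex body $K\subset\R^d$ and all $t\ge2$,
\begin{equation}\label{eq:main}
\bigl|\E L(\eta_{tK})-\beta\vol(K)\,t^d-\gamma|\partial K|\,t^{d-1}\bigr|\le Ct^{d-1}(\log t)^{-\alpha}.
\end{equation}
Moreover, for all $R\ge2$,
\begin{equation}\label{eq:torus}
\bigl|\E L(\eta_{\T_R})-\beta R^d\bigr|\le CR^{d-1}(\log R)^{-\alpha}.
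\end{equation}
\end{theorem}

The expansion also holds for a fixed number of points, as shown in Section \ref{sec:binomial}.

\begin{theorem}\label{thm:binomial}
Let $\Omega$ be a convex body of unit volume, or the torus $\T_1$, for which we set $|\partial\Omega|=0$. Let $L_n$ be the length of the optimal matching of $n$ independent uniform points in $\Omega$. Then, as $n\to\infty$,
\[
\E L_n=\beta n^{1-1/d}+\gamma|\partial\Omega|\,n^{1-2/d}+o(n^{1-2/d}).
\]
If $d\ge3$, the error term is $O(n^{1-2/d}(\log n)^{-\alpha})$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item In the plane, $\E L_n-\beta\sqrt n$ converges to $4\gamma>0$ for the unit square and to $0$ for the unit torus.
\item No smoothness of $\partial K$ is assumed. By the isoperimetric inequality, among convex bodies of unit volume the second term is smallest for the ball.
\item By Theorem \ref{thm:parity} below, $L(\eta_{tK})$ has standard deviation $O(t^{d/2})$. For $d\ge3$ the surface term is therefore visible in a single sample: $t^{1-d}(L(\eta_{tK})-\beta\vol(K)t^d)$ converges to $\gamma|\partial K|$ in $L^2$.
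\item The proof also gives exponential tails for the edge lengths of the optimal matching, uniformly up to the boundary; see Corollary \ref{cor:parity}.
\end{enumerate}
\end{remark}

{\bf Method} We place $tK$ inside a torus and compare the optimal matching of the points of $tK$ with the optimal matching of the whole torus. They differ along alternating paths that start at the boundary, and the main step is to show that few of these paths are long. By duality, the alternating sum of edge lengths along a path is bounded wherever another path passes nearby. A bounded sequence has nearly equal averages before and after a typical index, at most scales. Moving the corresponding vertex shifts one average and not the other, so this near equality is improbable. Long paths therefore rarely come close to each other, and there is room for only a few of them.

In the plane this is not enough, since pairing up the ends of even one long path could cost as much as the perimeter. A separate estimate on parity changes deals with this. What remains is an optimisation problem of finite range, for which the boundary may be treated as flat.

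Several ingredients have precedents. The duality is that of Edmonds and Johnson \cite{EJ}, read geometrically as in the moat packings of J\"unger and Pulleyblank \cite{JP}. Krishnan and Ray \cite{KR} exclude bi-infinite alternating paths, by local modifications of the weights, in the ground state of the lattice monomer-dimer model. That model allows unmatched vertices at a finite cost, so it has no parity obstruction. Playing a bound on an energy difference against its random fluctuations is the strategy of Aizenman and Wehr \cite{AW}. Our parity estimate is an analogue of the gauge-symmetry bound on domain wall energies in spin glasses, usually attributed to Aizenman and Fisher and to Newman and Stein \cite{NS}. Parities along a chain of cells are also central in \cite{Feng}. The proof that $\gamma>0$ looks for local gains across an interface, in the spirit of \cite{Rhee94}.

\subsection{Perspectives}

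The argument needs both the decomposition into alternating paths and an exact dual problem. It does not apply to the travelling salesman tour or the Steiner tree, for which the existence of a surface term remains open. We have not tried to optimise $\alpha$. The simulations in \cite{BM,HBM} suggest that the true error in \eqref{eq:torus} is bounded, which is far beyond our method.

\section{Parity estimates}

Adding two points $x,y$ to a configuration can change $L$ by as much as $|x-y|$. For Poisson input the typical change is at most of order $\sqrt{|x-y|}$. The next result gives this for any number of points.

\begin{theorem}\label{thm:parity}
Let $\eta=\eta_\Omega$, and let $\Gamma\subset\Omega$ be a connected set that can be covered by $n$ balls of radius $1$. Let $Z\subset\Omega$ and $U\subset\Gamma$ be deterministic finite sets, with $U$ even. Then, for $s\ge0$,
\begin{equation}\label{eq:parity}
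\P\bigl(|L(\eta+Z+U)-L(\eta+Z)|>C\#U+s\bigr)\le8\exp\bigl(-c\min(s^2/n,s)\bigr).
\end{equation}
Furthermore, $\Var L(\eta)\le C\vol(\Omega)$.
\end{theorem}

The proof is given in Section \ref{sec:proof-parity}. We use the following consequences.

\begin{corollary}\label{cor:parity}
Let $\eta=\eta_\Omega$.
\begin{itemize}
\item[(i)] Let $Z\subset\Omega$ be finite and $x,y\in Z$. The probability that $xy$ is an edge of an optimal matching of $\eta\cup Z$ is at most $Ce^{-c|x-y|}$.
\item[(ii)] Let $\Omega$ be $tK$ or $\T_t$, and put $\Theta(X)=\sup_{x,y\in\Omega}|L(X+x+y)-L(X)|\le Ct$. Then
\[
\P(\Theta(\eta)>Ct^{2/3})\le Ct^{2d}\exp(-ct^{1/3}).
\]
\item[(iii)] Let $D=tK$, and let $\Omega$ be $D$ or a torus in which $D$ is isometrically embedded. For $1\le\kappa\le\sqrt t$ put
\[
\Delta_\kappa(\eta)=\sup_U\bigl(|L(\eta+U)-L(\eta)|-\kappa\#U\bigr),
\]
where $U$ ranges over the even subsets of $D$ with at most two points outside $\partial D$. Then $\E\Delta_\kappa(\eta)\le C\kappa^{-1/4}t^{d-1}$.
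\end{itemize}
\end{corollary}

\begin{proof}
On the event in (i), $L(\eta+Z+x+y)\le L(\eta+Z)-|x-y|$. Apply \eqref{eq:parity} with $\Gamma$ a shortest segment from $x$ to $y$. For (ii), by (F3) it is enough to let $x,y$ range over a $1$-net of $\Omega$. Apply \eqref{eq:parity} to each pair, with $s=t^{2/3}$.

For (iii), let $Z_1$ be a maximal $\kappa$-separated subset of $\partial D$. It has at most $C(t/\kappa)^{d-1}$ points. As $\partial D$ is connected, $Z_1$ has a spanning tree whose edges have length at most $2\kappa$. If $d\ge3$, join each point of $U$ to a nearest point of $Z_1$. Then (F3) gives the deterministic bound $\Delta_\kappa\le C(t+\kappa^{2-d}t^{d-1})\le Ct^{d-1}/\kappa$.

If $d=2$, let also $Z_2$ be a $t\kappa^{-1/4}$-net of $D$ with at most $C\kappa^{1/2}$ points. Move the points of $U\cap\partial D$ to nearest points of $Z_1$ and the other points to nearest points of $Z_2$, and count the images modulo $2$. This gives an even set $U'$, and by (F3)
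\[
|L(\eta+U)-L(\eta+U')|\le\kappa\#U+2t\kappa^{-1/4}.
\]
The set $U'$ has at most $Ct/\kappa$ points, and takes at most $2^{\#Z_1}(1+\#Z_2)^2\le e^{Ct/\kappa}$ values. Let $\Gamma$ be the union of $\partial D$ and of segments joining the points of $Z_2$ to $\partial D$, so that $n\le C\kappa^{1/2}t$. By \eqref{eq:parity} and a union bound,
\[
\E\max_{U'}|L(\eta+U')-L(\eta)|\le C\bigl(t/\kappa+\sqrt{nt/\kappa}\bigr)\le C\kappa^{-1/4}t.\qedhere
\]
\end{proof}

\section{Two-term asymptotics}

\subsection{Alternating paths}\label{sec:paths}

Let $D=tK$ and
\begin{equation}\label{eq:R}
R\ge\max(t,4\diam D).
\end{equation}
Let $\vartheta$ be a uniform random rotation. Given $\vartheta$, let $\eta$ be a Poisson process of unit intensity on the torus $\R^d/\vartheta(R\Z^d)$, and let $M$ be its optimal matching. We identify $\eta$ and $M$ with their periodic lifts to $\R^d$. The law of $(\eta,M)$ depends only on $R$ and is invariant under rigid motions. The restriction of $\eta$ to a set of diameter less than $R$ is a Poisson process. Given $\vartheta$, the body $D$ embeds isometrically in the torus, and since edges are shortest segments, at most one lift of each edge meets $D$.

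Let $X=\eta\cap D$, and let $N$ be the optimal matching of $X$. By the Mecke formula and Corollary \ref{cor:parity}(i), for measurable $f\ge0$,
\begin{equation}\label{eq:edges}
\E\sum_{(x,y):\,xy\in M\cup N}f(x,y)\le C\iint f(x,y)e^{-c|x-y|}\,dx\,dy.
\end{equation}
In particular $\beta_R:=R^{-d}\E L(\eta_{\T_R})$ is bounded.

Let $Y$ be the set of points where the edges of $M$ meet $\partial D$, and let $M_D$ be the family of non-empty segments $e\cap D$, $e\in M$. By translation invariance, almost surely these segments are non-degenerate and have distinct endpoints, and $X\cap\partial D=\emptyset$. Thus $M_D$ covers once every point of $X\cup Y$, except possibly the point left unmatched by $M$. It is an optimal matching of the set it covers, since otherwise (F1) would give a matching shorter than $M$. Invariance under rigid motions gives
\begin{equation}\label{eq:crofton}
\E|M_D|=\beta_R\vol(D),\qquad\E\#Y=c_d\,\beta_R|\partial D|,
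\end{equation}
where $c_d$ is the mean absolute value of a coordinate of a uniform unit vector. The second identity comes from $\int\#([x,x+u]\cap\partial D)\,dx=\int_{\partial D}|\langle u,\nu\rangle|\,d\mathcal H^{d-1}$, where $\nu$ is the outer normal.

Call \emph{terminals} the points of $Y$ and the at most two points of $X$ left unmatched by $M$ or by $N$. Consider the graph formed by the edges that belong to exactly one of $M_D$ and $N$. Terminals have degree at most $1$ in it, and the other points of $X$ have degree $0$ or $2$. It has no cycle, because a cycle would carry two optimal matchings of the same subset of $X$. So it is a disjoint union of alternating paths with both ends at terminals. We call these simply the \emph{paths}. Every point of $Y$ is an end of a path. With $\cost(P)=|P\cap N|-|P\cap M_D|$, we have
\begin{equation}\label{eq:decomp}
L(X)=|M_D|+\sum_P\cost(P).
\end{equation}
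A path is \emph{$r$-short} if both its ends are in $Y$ and it has diameter at most $r$ once its end segments are extended to full edges of $M$.

\begin{theorem}\label{thm:paths}
Under \eqref{eq:R}, for $3\le r\le t$, the expected number of paths that are not $r$-short is at most $Ct^{d-1}(\log r)^{-5\alpha}$.
\end{theorem}

The proof is given in Section \ref{sec:proof-paths}.

\subsection{Comparison with a torus}

Theorem \ref{thm:paths} makes the sum in \eqref{eq:decomp} essentially local. This leads to an expansion whose coefficients depend on the torus, but not on the body.

\begin{theorem}\label{thm:compare}
There are real numbers $\gamma(s,R)$, defined for $s$ large and $R\ge s$, independent of $K$ and bounded in $R$ for each $s$, with the following property. For every convex body $K$, all $t\ge s\ge C$ and all $R$ satisfying \eqref{eq:R},
\begin{equation}\label{eq:compare}
\bigl|\E L(\eta_{tK})-\beta_R\vol(K)\,t^d-\gamma(s,R)|\partial K|\,t^{d-1}\bigr|\le Ct^{d-1}(\log s)^{-\alpha}.
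\end{equation}
\end{theorem}

The proof is given in Section \ref{sec:proof-compare}.

\subsection{Proof of Theorem \ref{thm:poisson}}\label{sec:proof-main}

It is enough to consider large $t$ and $R$.

\medskip
{\bf Convex bodies} For each $s$, choose a sequence $R\to\infty$ along which $\beta_R$ and $\gamma(s,R)$ converge, to $\beta'$ and $\gamma(s)$ say. Then \eqref{eq:compare} holds with these limits for every $K$ and all $t\ge s\ge C$. Taking for $K$ the unit cube and letting $t\to\infty$ gives $\beta'=\beta$. Hence
\[
b_K(t):=\frac{\E L(\eta_{tK})-\beta\vol(K)t^d}{|\partial K|t^{d-1}}
\quad\text{satisfies}\quad|b_K(t)-\gamma(s)|\le C(\log s)^{-\alpha},\qquad t\ge s\ge C.
\]
By Cauchy's criterion $b_K(t)$ converges, and its limit is within $C(\log s)^{-\alpha}$ of $\gamma(s)$. This limit is therefore $\gamma:=\lim_s\gamma(s)$, which does not depend on $K$. Taking $s=t$ gives \eqref{eq:main}.

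\medskip
{\bf The torus} Let $K$ be the ball of radius $1/8$ and let $s=R/2$. Both $t=R/2$ and $t=R$ satisfy \eqref{eq:R}. For these two values, \eqref{eq:main} and \eqref{eq:compare} give
\[
\bigl|(\beta_R-\beta)\vol(K)\,t+(\gamma(s,R)-\gamma)|\partial K|\bigr|\le C(\log R)^{-\alpha}.
\]
By subtraction, $|\beta_R-\beta|\le CR^{-1}(\log R)^{-\alpha}$, which is \eqref{eq:torus}.

\medskip
{\bf Positivity of $\gamma$} Let $D_1=[-t,0]\times[0,t]^{d-1}$ and $D_2=[0,t]^d$. Let $X$ be a unit Poisson process on $D_1\cup D_2$, and let $N_i$ be the optimal matching of $X_i=X\cap D_i$. By \eqref{eq:main},
\begin{equation}\label{eq:merge}
\E\bigl[L(X_1)+L(X_2)-L(X)\bigr]=(2\gamma+o(1))\,t^{d-1}.
\end{equation}
Let $0<\varepsilon<1/20$. For $p\in\{0\}\times\{1,\dots,\lfloor t\rfloor-1\}^{d-1}$, let $B_p$ and $B_p'$ be the balls of radius $\varepsilon$ centred at $p$ and at $p+10\varepsilon(0,1,0,\dots,0)$. Let $A_i(p)$ be the event that $N_i$ has an edge from $B_p$ to $B_p'$. We claim that $\P(A_i(p))\ge c$ for a suitable fixed $\varepsilon$.

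Fix $x\in B_p\cap D_i$ and $y\in B_p'\cap D_i$, and suppose that $xy$ is not an edge of the optimal matching of $X_i+x+y$. If one of $x,y$ is unmatched, then by optimality the other is matched to a point of $X_i$ at distance at most $|x-y|\le12\varepsilon$. This has probability at most $C\varepsilon^d$. Otherwise there are edges $xu$ and $yv$ with $u,v\in X_i$. Then $|x-u|+|y-v|\le|x-y|+|u-v|$, and so
\begin{equation}\label{eq:aligned}
|x-u|+|x-v|-|u-v|\le24\varepsilon.
\end{equation}
By Corollary \ref{cor:parity}(i) and the Mecke formula, there is $\rho=\rho(d)$ such that $x$ or $y$ has an edge longer than $\rho$ with probability at most $1/4$. The expected number of pairs $u,v\in X_i$ within distance $\rho+1$ of $x$ that satisfy \eqref{eq:aligned} tends to $0$ with $\varepsilon$, uniformly in $x$, because $\{(u,v):x\in[u,v]\}$ is negligible. So for $\varepsilon$ small enough, $xy$ is an edge with probability at least $1/2$. Now $N_i$ has at most one edge from $B_p$ to $B_p'$, since two such edges could be exchanged for shorter ones. The Mecke formula gives $\P(A_i(p))\ge c\varepsilon^{2d}$, as claimed.

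The events $A_1(p)$ and $A_2(p)$ are independent. When both occur, replace the two edges, of length at least $8\varepsilon$ each, by an edge inside $B_p$ and an edge inside $B_p'$. This saves at least $12\varepsilon$. After doing so for every $p$, at most two points of $X$ are unmatched. Hence the left side of \eqref{eq:merge} is at least $ct^{d-1}-\E\Theta(X)\ge ct^{d-1}-Ct^{2/3}$, by Corollary \ref{cor:parity}(ii). Thus $\gamma>0$. \qed

\section{Application to samples of fixed size}\label{sec:binomial}

We prove Theorem \ref{thm:binomial}. In the plane, the fluctuation of the number of Poisson points changes the length by an amount comparable to the surface term, so a Tauberian argument is needed. Write $m_n=\E L_n$ and $\sigma_n^2=\Var L_n$. Let $\Pi_\lambda$ be an independent Poisson variable with mean $\lambda$. By scaling, Theorems \ref{thm:poisson} and \ref{thm:parity} give
\begin{align}
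\E m_{\Pi_\lambda}&=\beta\lambda^{1-1/d}+\gamma|\partial\Omega|\lambda^{1-2/d}+O\bigl(\lambda^{1-2/d}(\log\lambda)^{-\alpha}\bigr),\label{eq:borel}\\
\E\sigma^2_{\Pi_\lambda}&\le\Var L_{\Pi_\lambda}\le C\lambda^{1-2/d}.\label{eq:avgvar}
\end{align}

\begin{lemma}\label{lm:slow}
For $n\ge2$ and $0\le k\le\sqrt n$,
\[
|m_{n+k}-m_n|\le Cn^{-1/(3d)}+C\sqrt{k+1}\;n^{1/4-1/d}.
\]
\end{lemma}

\begin{proof}
Let $j$ be even, and let $X=\{x_1,\dots,x_j\}$ be the sample. By (F2), $L_{j-1}=\min_zL(X+x_j+z)$, so $|L_j-L_{j-1}|\le\Theta(X)$. Apply Corollary \ref{cor:parity}(ii) with $t=j^{1/d}$, and condition on the Poisson process having $j$ points, an event of probability at least $c/\sqrt j$. After rescaling we get
\begin{equation}\label{eq:one}
|m_j-m_{j-1}|\le Cj^{-1/(3d)}.
\end{equation}

Let $q(x,\cdot)$ be the uniform density on $\{y\in\Omega:|x-y|\le j^{-1/d}\}$. Then $q\le Cj$ and $\int q(x,y)\,dx\le C$. The variable $G=\frac1{j(j-1)}\sum_{i\ne i'}q(x_i,x_{i'})$ has mean $1$. Also $\Var G\le C/j$, since two terms have covariance $O(1)$ if they share one index and $O(j)$ if they share both. By symmetry $\E[GL_j]=\E[q(x_1,x_2)L_j]$, and by (F3) this is within $j^{-1/d}$ of $\E[q(x_1,x_2)L(\{x_3,\dots,x_j\})]=m_{j-2}$. Therefore
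\begin{equation}\label{eq:two}
|m_j-m_{j-2}|\le j^{-1/d}+|\Cov(G,L_j)|\le j^{-1/d}+C\sigma_j/\sqrt j.
\end{equation}

Since $\P(\Pi_n=j)\ge c/\sqrt n$ for $n\le j\le n+2\sqrt n$, \eqref{eq:avgvar} shows that the sum of $\sigma_j^2$ over this range is at most $Cn^{3/2-2/d}$. Round $n$ and $n+k$ up to even integers using \eqref{eq:one}, sum \eqref{eq:two} between them, and apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:binomial}]
Let $d\ge3$. Iterating Lemma \ref{lm:slow} gives
\[
|m_j-m_n|\le Cn^{1/2-1/d}\bigl(1+|j-n|/\sqrt n\bigr),\qquad n/2\le j\le2n.
\]
Other values of $\Pi_n$ contribute an exponentially small amount, as $m_j\le Cj$. Hence $|\E m_{\Pi_n}-m_n|\le Cn^{1/2-1/d}$. Since $1/2-1/d<1-2/d$, the result follows from \eqref{eq:borel}.

Let $d=2$ and $s_n=m_n-\beta\sqrt n$. As $\E\sqrt{\Pi_\lambda}=\sqrt\lambda+o(1)$, \eqref{eq:borel} says that $e^{-\lambda}\sum_ns_n\lambda^n/n!$ tends to $\gamma|\partial\Omega|$ as $\lambda\to\infty$. By Lemma \ref{lm:slow}, $s_{n+k}-s_n\to0$ whenever $n\to\infty$ and $0\le k=o(\sqrt n)$. Schmidt's Tauberian theorem for Borel summability \cite[Theorem 241]{Hardy} states that a sequence with these two properties converges to the same limit.
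\end{proof}

\section{Proofs}

The constants $C,c$ below never depend on $t$ or $R$. We first record the small-ball estimate.

\begin{lemma}\label{lm:smallball}
Let $a\ne b$ be points of $\R^d$, and let $\rho\ge1$, $0<\delta<1$ and $\lambda\in\R$. The set of points $v$ within distance $\rho$ of both $a$ and $b$ such that $\bigl||v-a|-|v-b|-\lambda\bigr|\le\delta$ has volume at most
\[
C\delta^{1/3}\bigl(\rho+\rho^{d+2}/|a-b|\bigr).
\]
\end{lemma}

\begin{proof}
The points within $\delta^{1/3}$ of the line $ab$ contribute at most $C\rho\delta^{1/3}$. Put $l=|a-b|$. On a parallel line at distance $s>\delta^{1/3}$, the function $|v-a|-|v-b|$ has the form $\sqrt{x^2+s^2}-\sqrt{(x-l)^2+s^2}$. On the interval where both distances are at most $\rho$, its derivative is
\[
\int_{x-l}^x\frac{s^2\,dy}{(y^2+s^2)^{3/2}}\ge l\delta^{2/3}\rho^{-3}.
\]
So the set meets this line in length at most $2\delta^{1/3}\rho^3/l$. Integrate over the lines with $s\le\rho$.
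\end{proof}

\subsection{Proof of Theorem \ref{thm:parity}}\label{sec:proof-parity}

Let $\{z_1,\dots,z_m\}$ be a maximal subset of $\Gamma$ with mutual distances at least $1$, so that $m\le Cn$. As $\Gamma$ is connected, so is the graph that joins $z_i$ and $z_j$ when $|z_i-z_j|<2$. The vertices of a finite connected graph can be listed so that consecutive ones are at graph distance at most $3$ \cite{Kar}. We may thus assume that $|z_i-z_{i+1}|\le6$. Assign each point of $\Omega$ within distance $1$ of $\{z_1,\dots,z_m\}$ to a nearest $z_i$. This gives disjoint cells $V_1,\dots,V_m$, which cover $\Gamma$ and have volumes between $c$ and $2^d$. Let $\zeta_i=\eta\cap V_i$ and $\zeta=\zeta_1+\dots+\zeta_m$.

For a finite set $X$, let $[X]$ be $X$ if $X$ is even and $X+z_m$ if $X$ is odd. Thus $[X]=\sum_{x\in X}(x+z_m)$. For a deterministic finite set $F$ and $0\le i\le m$, put
\[
g_i(F)=\E L(F+[\zeta_{i+1}+\dots+\zeta_m]).
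\]
We claim that
\begin{equation}\label{eq:absorb}
|g_i(F+x+z_m)-g_i(F)|\le C\qquad\text{for }x\in V_j\text{ and }i\le j.
\end{equation}
By conditioning on $\zeta_{i+1},\dots,\zeta_j$, it is enough to treat $i=j$. Each $\zeta_l$ is empty with probability at least $c$, and is a single uniform point with probability at least $c$. So it can be sampled as follows, for a constant $q>0$. With probability $q$ the cell is \emph{open}; in this case we draw a uniform point $\xi_l\in V_l$, and a fair coin decides whether $\zeta_l$ is $\emptyset$ or $\{\xi_l\}$. Otherwise $\zeta_l$ is drawn from the residual law.

Let $l$ be the first open cell after $j$ and put $\xi=\xi_l$. If there is none, put $l=m$ and $\xi=z_m$. Reversing the coin of the first open cell, if there is one, preserves the joint law. In both cases it adds $\xi+z_m$ to $[\zeta_{j+1}+\dots+\zeta_m]$. Hence
\[
g_j(F+x+z_m)=\E L(F+[\zeta_{j+1}+\dots+\zeta_m]+x+\xi).
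\]
By (F3) this differs from $g_j(F)$ by at most $\E|x-\xi|\le2+6\E(l-j)\le2+6/q$, which proves \eqref{eq:absorb}.

Put $F_i=F+[\zeta_1+\dots+\zeta_i]$. Then $g_i(F_i)$, $0\le i\le m$, is a martingale from $g_0(F)$ to $L(F+[\zeta])$. By \eqref{eq:absorb}, $g_i(F_i)$ is within $C\#\zeta_i$ of $g_i(F_{i-1})$, which depends only on the earlier cells. So the $i$-th increment $d_i$ satisfies $|d_i|\le C(1+\#\zeta_i)$. It follows that $\E[e^{\theta d_i}\mid\zeta_1,\dots,\zeta_{i-1}]\le e^{C\theta^2}$ for $|\theta|\le1$, and by Chernoff's bound
\begin{equation}\label{eq:bernstein}
\P\bigl(|L(F+[\zeta])-g_0(F)|>s/2\bigr)\le2\exp\bigl(-c\min(s^2/n,s)\bigr).
\end{equation}
Since $U=[U]$, \eqref{eq:absorb} also gives $|g_0(F+U)-g_0(F)|\le C\#U$.

Now condition on $\eta\setminus\zeta$ and let $F=Z+(\eta\setminus\zeta)$. Then $\eta+Z$ equals $F+[\zeta]$ or $F+z_m+[\zeta]$. Applying \eqref{eq:bernstein} to the four sets $F$, $F+U$, $F+z_m$ and $F+z_m+U$ proves \eqref{eq:parity}.

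For the variance, take $\Gamma=\Omega$ and $F=\emptyset$. Then $\zeta=\eta$ and $\Var L([\eta])\le Cm\le C\vol(\Omega)$. Finally, by (F2) and (F3), $|L(\eta)-L([\eta])|\le\diam\Omega\le C\vol(\Omega)^{1/2}$. \qed

\subsection{Proof of Theorem \ref{thm:paths}}\label{sec:proof-paths}

Orient each path from its lexicographically smaller end. For a vertex $v$ of a path, let $h(v)$ be the signed length of the path up to $v$, with the edges of $N$ counted positively and those of $M_D$ negatively.

\begin{lemma}\label{lm:dual}
One can assign to the paths numbers $\err(P)\ge0$, with $\E\sum_P\err(P)\le Ct^{d-1}$, so that
\begin{equation}\label{eq:dual}
|h(v)|\le\err(P)+|v-v'|
\end{equation}
whenever $v$ is a vertex of $P$ and $v'$ is a vertex of another path.
\end{lemma}

\begin{proof}
Say that an edge \emph{crosses} a set $S$ if exactly one of its ends is in $S$. We use the following theorem of Edmonds and Johnson \cite{EJ}. Consider a finite connected graph with non-negative edge lengths, and an even set $O$ of vertices. The least length of a subgraph whose odd-degree vertices are $O$ equals the maximum of $\sum_S\pi_S$. Here $S$ ranges over the vertex sets with $S\cap O$ odd, the weights $\pi_S$ are non-negative, and the total weight of the sets crossed by an edge may not exceed its length.

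Let $T$ be the set of terminals, which we may assume non-empty, and let $X^\circ=X\setminus T$. Apply the theorem to the complete graph on $X^\circ\cup\{*\}$, where $xy$ has length $|x-y|$ and $x*$ has length $\dist(x,T)$. Take for $O$ whichever of $X^\circ$ and $X^\circ\cup\{*\}$ is even. After replacing the sets containing $*$ by their complements, we get optimal weights $\pi_S$ on the odd sets $S\subset X^\circ$, with
\begin{equation}\label{eq:feasible}
\sum_{S\text{ crossed by }xy}\pi_S\le|x-y|,\qquad x,y\in X^\circ\cup T.
\end{equation}
In an optimal subgraph, replace each edge $x*$ by a segment from $x$ to a nearest terminal. By (F1), $L(X^\circ\cup T')\le\sum_S\pi_S$ for some $T'\subset T$ with $X^\circ\cup T'$ even. Each of $M_D$ and $N$ is an optimal matching of an even set $X^\circ\cup T''$ with $T''\subset T$. So by (F3),
\[
\mathcal E:=|M_D|+|N|-2\sum_S\pi_S\le2\tau,
\]
where $\tau$ is the least length of a tree whose vertex set contains $T$. Connecting $T$ through a $1$-net of $\partial D$ gives $\tau\le C(\#Y+t^{d-1})$. Hence $\E\mathcal E\le Ct^{d-1}$ by \eqref{eq:crofton}.

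An odd set $S\subset X^\circ$ is crossed by an odd number of edges of $M_D$ and by an odd number of edges of $N$. Call $S$ \emph{simple} if both numbers are $1$; otherwise they add up to at least $4$. Summing \eqref{eq:feasible} over the edges of both matchings shows that the sets which are not simple have total weight at most $\mathcal E/2$. For an edge $e$ of either matching, put
\[
\err(e)=|e|-\sum_{S\text{ simple, crossed by }e}\pi_S\ge0.
\]
The sum of $\err(e)$ over both matchings is $\mathcal E+2\sum_{S\text{ not simple}}\pi_S\le2\mathcal E$. Define $\err(P)=\sum_{e\in P}\err(e)$.

A path $P$ that has a vertex in a simple set $S$ crosses it at least twice, since the ends of $P$ lie outside $S$. So it crosses $S$ exactly twice, once with each sign, and no other path has a vertex in $S$. Now write each length in $h(v)$ as $\err(e)$ plus a sum of weights. A simple set $S$ contributes $\pm\pi_S$ if $v\in S$, and nothing otherwise. The simple sets that contain $v$ do not contain $v'$, so by \eqref{eq:feasible} their total weight is at most $|v-v'|$.
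\end{proof}

Let $\rho\ge2$ be an integer, and put
\[
\delta=\rho^{-6d-9},\qquad J=\rho^{12d+22},\qquad w=\rho^22^J.
\]
For $x\in D$ let $\dep(x)=\dist(x,\partial D)$. By the co-area formula and the monotonicity of the surface area of convex sets,
\begin{equation}\label{eq:shell}
\vol\{x\in D:a<\dep(x)\le b\}\le C(b-a)t^{d-1},\qquad0\le a<b.
\end{equation}
Call a path \emph{tame} if $\err(P)\le\rho$. Call a vertex of a path \emph{marked} if it is not an end, has depth at most $w$, and is within distance $\rho$ of a vertex of another path. By \eqref{eq:dual}, $|h|\le2\rho$ at the marked vertices of tame paths.

\begin{lemma}\label{lm:marked}
Let $\mu$ be the number of marked vertices of depth greater than $\rho$ on tame paths. Then $\E\mu\le C\rho^{-2}wt^{d-1}$.
\end{lemma}

\begin{proof}
Suppose that a vertex $v$ has at least $k$ marked vertices on each side along its path. Let $A_k(v)$ be the average of $h$ over the $k$ marked vertices that follow $v$, minus its average over the $k$ marked vertices that precede $v$.

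For every finitely supported real sequence $(h_i)_{i\in\Z}$,
\[
\sum_{k=2,4,8,\dots}\ \sum_{i\in\Z}\Bigl(\frac1k\sum_{l=1}^k(h_{i+l}-h_{i-l})\Bigr)^2\le C\sum_{i\in\Z}h_i^2.
\]
This follows from Parseval's identity, because $|k^{-1}\sum_{l\le k}\sin l\theta|\le C\min(k|\theta|,1/(k|\theta|))$ for $|\theta|\le\pi$. Apply it, for each tame path, to the values of $h$ at the successive marked vertices, extended by zero. Sum over the paths and take expectations using \eqref{eq:shell}. We find a deterministic $k\in\{2,4,\dots,2^J\}$ such that
\begin{equation}\label{eq:goodscale}
\E\sum_vA_k(v)^2\le C\rho^2J^{-1}wt^{d-1},
\end{equation}
where $v$ ranges over the marked vertices of tame paths at which $A_k$ is defined.

Each vertex $v$ counted by $\mu$ is in one of four cases.
\begin{itemize}
\item[(a)] $A_k(v)$ is not defined. This concerns at most $2k$ vertices per path, and there are at most $\#Y+2$ paths. The expected number is at most $C2^Jt^{d-1}$.
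\item[(b)] The edge of $M$ or of $N$ at $v$ is longer than $\rho$. By \eqref{eq:edges} and \eqref{eq:shell}, the expected number is at most $Ce^{-c\rho}wt^{d-1}$.
\item[(c)] $|A_k(v)|>\delta$. By \eqref{eq:goodscale}, the expected number is at most $C\rho^2\delta^{-2}J^{-1}wt^{d-1}$.
\item[(d)] Both edges at $v$ have length at most $\rho$, and $|A_k(v)|\le\delta$.
\end{itemize}
The first three bounds are at most $C\rho^{-2}wt^{d-1}$.

For (d), condition on $\vartheta$ and use the Mecke formula, so that the configuration on the torus is $\eta+v$ and $v$ is integrated over $D$. Let $a$ and $b$ be the partners of $v$ in $N$ and $M$. They are distinct because $v$ is on a path, and they lie in $\eta\cap D$ because $\dep(v)>\rho$. The rest of $N$ is the optimal matching of $(\eta\cap D)\setminus\{a\}$, and the rest of $M$ is the optimal matching of $\eta\setminus\{b\}$.

So $(\eta,a,b)$ determines the set $Y$ and all the paths, except for the position of $v$. It also determines which other vertices on the path of $v$ are marked, since this depends only on their own positions and on the other paths. The two edges at $v$ enter $h$ at every vertex after $v$ and at no vertex before $v$. Consequently
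\[
A_k(v)=|v-a|-|v-b|-\lambda(\eta,a,b),
\]
for a number $\lambda(\eta,a,b)$ that does not depend on $v$. Apply Lemma \ref{lm:smallball} to the integral over $v$, and sum over the pairs $a,b\in\eta\cap D$ with $\dep(a)\le2w$ and $|a-b|\le2\rho$. The expected number of vertices in case (d) is at most
\[
Cwt^{d-1}\int_{|u|\le2\rho}\delta^{1/3}\bigl(\rho+\rho^{d+2}/|u|\bigr)\,du\le C\delta^{1/3}\rho^{2d+1}wt^{d-1}=C\rho^{-2}wt^{d-1}.\qedhere
\]
\end{proof}

We can now count the paths. By Lemma \ref{lm:dual}, the expected number of paths that are not tame is at most $Ct^{d-1}/\rho$. At most two paths have an end outside $Y$. Call a path \emph{deep} if it is tame, has both ends in $Y$, and has a vertex of depth greater than $w$. Let $n_*$ be the number of deep paths.

For $1\le i\le w/\rho-1$, select on each deep path the first vertex $x$ of depth greater than $i\rho$. There are three possibilities.
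\begin{itemize}
\item The depth of $x$ exceeds $(i+1)\rho$. Then $x$ has an edge of length at least $\dep(x)-i\rho$. By \eqref{eq:edges} and \eqref{eq:shell}, for each $i$ the expected number of such points is at most $Ce^{-c\rho}t^{d-1}$.
\item The depth of $x$ is at most $(i+1)\rho$ and $x$ is not marked. For each $i$, the balls of radius $\rho/2$ around these vertices are disjoint, and lie at depths between $(i-1)\rho$ and $(i+2)\rho$. By \eqref{eq:shell} there are at most $C\rho^{1-d}t^{d-1}$ of them.
\item The depth of $x$ is at most $(i+1)\rho$ and $x$ is marked. Over all $i$, this happens at most $\mu$ times.
\end{itemize}
Summing over $i$ gives $(w/\rho-1)\E n_*\le C\rho^{-2}wt^{d-1}+\E\mu$. By Lemma \ref{lm:marked}, $\E n_*\le Ct^{d-1}/\rho$.

The remaining paths have both ends in $Y$ and all their vertices at depth at most $w$. By \eqref{eq:shell}, the expected number of them with more than $w^2$ vertices in $X$ is at most $Ct^{d-1}/w$. By \eqref{eq:edges}, the expected number of edges of $M\cup N$ that are longer than $w$, and either meet $\partial D$ or have an end in $D$ at depth at most $w$, is at most $Ce^{-cw}t^{d-1}$. Every path not yet counted is $2w^3$-short.

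Take the largest $\rho$ such that $2w^3\le r$. Then $\rho\ge c(\log r)^{1/(12d+22)}=c(\log r)^{5\alpha}$, and the expected number of paths that are not $r$-short is at most $2+Ct^{d-1}/\rho\le Ct^{d-1}/\rho$. If there is no such $\rho\ge2$, then $r\le C$ and the claim follows from \eqref{eq:crofton}. \qed

\subsection{Proof of Theorem \ref{thm:compare}}\label{sec:proof-compare}

We keep the setting of Section \ref{sec:paths}, and assume by translation that $0$ is an interior point of $K$. Put
\[
r=s^{1/(32(d+2))},\qquad\kappa=(\log r)^{4\alpha},\qquad\ell=r^4.
\]
For $s$ large we have $r\ge3$, $1\le\kappa\le r\le\sqrt t$ and $\ell\sqrt d<R$.

\medskip
{\bf A problem of finite range} Let $D'\subset\R^d$ be closed and convex. A \emph{chain} for $D'$ is a sequence $x_0,\dots,x_{2m+1}$, $m\ge0$, of distinct points of $\eta$, of diameter at most $r$, such that
\begin{itemize}
\item $x_{2i}x_{2i+1}$ is an edge of $M$ that meets $D'$, for $0\le i\le m$;
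\item $x_0$ and $x_{2m+1}$ are outside $D'$, and the other points are in $D'$.
\end{itemize}
Its cost is
\[
\sum_{i=1}^m|x_{2i-1}-x_{2i}|-\sum_{i=0}^m\mathcal H^1\bigl([x_{2i},x_{2i+1}]\cap D'\bigr),
\]
and its \emph{gain} is $2\kappa$ minus its cost. For $A\subset\R^d$, let $W(A,D')\ge0$ be the largest total gain of a family of disjoint chains contained in $A$. A chain lies within distance $r$ of $\partial D'$, and its gain is at most $2r$ times its number of points. Hence
\begin{equation}\label{eq:Wbound}
W(A,D')\le2r\,\#\{x\in\eta\cap A:\dist(x,\partial D')\le r\}.
\end{equation}
Each chain for $D$ uses exactly two points of $Y$. The $r$-short paths extend to disjoint chains with the same costs. Write $W=W(\R^d,D)$, and let $n_r$ be the number of paths that are not $r$-short. We claim that
\begin{equation}\label{eq:sandwich}
-4\kappa n_r-\Delta_\kappa(\eta)\le L(X)-\bigl(|M_D|+\kappa\#Y-W\bigr)\le\kappa+\Delta_\kappa(X),
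\end{equation}
where $\Delta_\kappa(\eta)$ is computed on the torus and $\Delta_\kappa(X)$ in $D$.

For the upper bound, take a family of chains achieving $W$, and let $Y_0$ be the set of points of $Y$ that it does not use. In $M_D$, replace the segments of each chain by its edges $x_{2i-1}x_{2i}$. The result has length $|M_D|+\kappa(\#Y-\#Y_0)-W$. It is a matching of the even set $X+U$, where $U$ consists of $Y_0$ and of the point of $X$ left unmatched by $M$, if any. If $U$ is odd, remove one of its points; by (F2) this does not increase $L(X+U)$. Then $L(X)\le L(X+U)+\kappa(\#Y_0+1)+\Delta_\kappa(X)$, as required.

For the lower bound, let $U$ be the set of the $2n_r$ ends of the paths that are not $r$-short, and let $\Lambda$ be the total cost of these paths. Subdivide $M$ at $Y$, and along these paths replace the segments of $M_D$ by the edges of $N$. This changes the parity of the degree exactly at the points of $U$. By (F1) and (F2), $L(\eta+U)\le L(\eta)+\Lambda$ on the torus, and so $\Lambda\ge-2\kappa n_r-\Delta_\kappa(\eta)$. The $r$-short paths use at least $\#Y-2n_r$ points of $Y$ and have total gain at most $W$. Their total cost is therefore at least $\kappa(\#Y-2n_r)-W$. With \eqref{eq:decomp}, this proves \eqref{eq:sandwich}.

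Take expectations, and use \eqref{eq:crofton}, Corollary \ref{cor:parity}(iii) and Theorem \ref{thm:paths}. Since $\kappa^{-1/4}=\kappa(\log r)^{-5\alpha}=(\log r)^{-\alpha}$, we get
\begin{equation}\label{eq:reduced}
\bigl|\E L(X)-\beta_R\vol(D)-\kappa c_d\beta_R|\partial D|+\E W\bigr|\le Ct^{d-1}(\log s)^{-\alpha}.
\end{equation}

\medskip
{\bf Localisation} Let $Q$ be the image of $[-\ell/2,\ell/2)^d$ under an independent uniform rotation, and put
\[
\varphi(D')=\ell^{-d}\,\E W(Q,D').
\]
The function $\varphi$ depends on $s$ and $R$, but not on $K$ or $t$. It is rotation invariant, takes values in $[0,2r]$, and vanishes unless $\dist(0,\partial D')\le\ell\sqrt d$.

Tile $\R^d$ with translates of $Q$, with an independent uniform shift. The sum of $W(A,D)$ over the tiles $A$ is at most $W$, and by translation invariance its mean is $\int\varphi(D-x)\,dx$. The chains of an optimal family have non-negative gains, and each is cut by the tiling with probability at most $dr/\ell$. By \eqref{eq:Wbound}, $\E W\le Cr^2t^{d-1}$. Hence
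\begin{equation}\label{eq:tiles}
0\le\E W-\int_{\R^d}\varphi(D-x)\,dx\le\frac{dr}{\ell}\,\E W\le Ct^{d-1}/r.
\end{equation}

\medskip
{\bf Flattening the boundary} Write $x=(t+u)y$ with $y\in\partial K$, and let $\nu(y)$ be the outer normal, defined almost everywhere. Then $c\le\langle y,\nu(y)\rangle\le C$, and $\varphi(D-x)=0$ unless $|u|\le C\ell$. Thus
\begin{equation}\label{eq:polar}
\int_{\R^d}\varphi(D-x)\,dx=\int_{\partial K}\int_{|u|\le C\ell}\varphi\bigl(t(K-y)-uy\bigr)\,(t+u)^{d-1}\langle y,\nu(y)\rangle\,du\,\mathcal H^{d-1}(dy).
\end{equation}

Call $y\in\partial K$ \emph{round} if it belongs to a closed ball of radius $t^{-1/2}$ contained in $K$. As in \cite{SW}, most points are round. Indeed, the centres of such balls form a convex set $K'\supset(1-Ct^{-1/2})K$, and the nearest point projection onto $K'$ is $1$-Lipschitz and maps the round points onto $\partial K'$. So the points that are not round have measure at most $|\partial K|-|\partial K'|\le Ct^{-1/2}$.

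Let $y$ be round and $|u|\le C\ell$. Put
\[
D'=t(K-y)-uy,\qquad H=\{z:\langle z,\nu(y)\rangle\le-u\langle y,\nu(y)\rangle\}.
\]
Then $D'\subset H$, and $D'$ contains a ball of radius $\sqrt t$ tangent to $\partial H$ at $-uy$. So the points of $Q\cap H\setminus D'$ are within $\varepsilon:=C\ell^2/\sqrt t$ of $\partial H$, and $\varepsilon\le1$ for $s\ge C$. Let $\Sigma$ be the set of points of $Q$ within $\sqrt\varepsilon$ of $\partial H$.

Suppose that $\eta\cap\Sigma=\emptyset$. Then $D'$ and $H$ have the same chains in $Q$, and none of them has $m=0$. The two costs of a chain differ only through its two end edges. Each of these has length at most $r$ and extends over more than $2\sqrt\varepsilon$ in the direction $\nu(y)$, so it meets $H\setminus D'$ in length at most $r\sqrt\varepsilon/2$. Using \eqref{eq:Wbound} when $\eta\cap\Sigma\ne\emptyset$, we get in all cases
\[
|W(Q,D')-W(Q,H)|\le r\,\#(\eta\cap Q)\bigl(\sqrt\varepsilon+2\#(\eta\cap\Sigma)\bigr).
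\]
As $\vol(\Sigma)\le C\ell^{d-1}\sqrt\varepsilon$, it follows that $|\varphi(D')-\varphi(H)|\le Cr\ell^{d-1}\sqrt\varepsilon\le C\ell^{d+1}t^{-1/4}$.

In \eqref{eq:polar} we may therefore replace $\varphi(D')$ by $\varphi(H)$ for all $y$, and $(t+u)^{d-1}$ by $t^{d-1}$. The total error is at most
\[
Ct^{d-1}\bigl(\ell^{d+2}t^{-1/4}+r\ell t^{-1/2}+r\ell^2t^{-1}\bigr)\le Ct^{d-1}s^{-1/8}.
\]
By rotation invariance of $\varphi$, the inner integral then equals $t^{d-1}I$ for almost every $y$, where
\[
I=\int_\R\varphi(\{z:z_1\le v\})\,dv\in[0,4r\ell\sqrt d].
\]
With \eqref{eq:tiles}, this gives $\bigl|\E W-I|\partial D|\bigr|\le Ct^{d-1}/r$. Inserting this in \eqref{eq:reduced} proves \eqref{eq:compare} with $\gamma(s,R)=\kappa c_d\beta_R-I$, which does not depend on $K$ and is bounded in $R$. \qed

\end{document}
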